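\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\sect}[1]{\bigskip\bigskip\centerline{\bf #1}\nopagebreak\medskip}
\newcommand{\sub}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\smallskip{\sl Proof.}\ }
\newcommand{\bib}[1]{\par\smallskip[#1]\ }

\title{Embedded hypersurfaces and the Gromov norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract} Gabai's theorem computes the Gromov norm of a codimension 1 homology class of a 3-manifold from embedded surfaces. We show that this theorem extends to all dimensions greater than 4 and fails in dimension 4. In dimension 4, the least simplicial volume of an embedded representative can violate the triangle inequality and depends on the smooth structure. We compute its stable value.

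{\bf AMS Classification} 57R95, 57K40, 57K31, 57R65

{\bf Keywords} Thurston norm, Gromov norm, simplicial volume, hypersurfaces, graph manifolds, 4-manifolds

\sect{Introduction}

We determine in which dimensions the Gromov norm of a codimension 1 homology class can be computed from embedded hypersurfaces. The answer is: in every dimension except 4.

We begin with the definitions. All manifolds are smooth and oriented. The seminorm $\|\alpha\|_1$ of a real singular homology class $\alpha$ is the infimum of $\sum_i|a_i|$ over the cycles $\sum_i a_i\sigma_i$ representing $\alpha$. The simplicial volume of a closed manifold $Y$ is $\|Y\|=\|[Y]\|_1$, see [Gr]. A {\it hypersurface} in a closed connected manifold $M$ is a closed oriented submanifold of codimension 1, possibly disconnected or empty. For $\psi\in H^1(M)=H^1(M;\Z)$, put
$$\|\psi\|_G=\|\psi\cap[M]\|_1,\qquad v_M(\psi)=\inf_Y\|Y\|,$$
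where the infimum is over the hypersurfaces $Y\subset M$ dual to $\psi$. The function $\|\cdot\|_G$ is a seminorm, called the Gromov norm, and
$$v_M(\psi)\geq\|\psi\|_G. \eqno(0.1)$$

For $\dim M=3$ the function $v_M$ is twice the Thurston norm. W.~Thurston [Th1] showed that it is a seminorm, and D.~Gabai [Ga, Cor.~6.18] used taut foliations to show that (0.1) is an equality. The definitions make sense in any dimension, which raises two questions. Is $v_M$ always a seminorm? Is (0.1) always an equality? To our knowledge, neither has been answered in any dimension $\geq4$.

The closest earlier work is of two kinds. D.~Ruberman [Ru] applied (0.1) to 4-manifolds obtained by surgery on 2-knots, and found 2-knots which bound no graph manifold. Further restrictions on the 3-manifolds which can be embedded in a given homology class come from gauge theory; see M.~Taniguchi [Tan], where the general problem of describing these 3-manifolds is posed. In another direction, D.~Crowley and C.~L\"oh [CL] proved that in degrees $\neq3$ the seminorm $\|\cdot\|_1$ is computed by simplicial volumes of {\it singular} manifolds representing multiples of a class. J.-F.~Lafont and Ch.~Pittet [LP] obtained the same in degree 3 up to a constant factor. These two papers do not address embeddings. (A different extension of the Thurston norm, based on $L^2$-homology, is studied in [FL], [JKS].)

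Our first theorem answers both questions in high dimensions.

\sub{Theorem 1.} {\sl If $M$ is a closed connected manifold of dimension $\geq5$, then $v_M(\psi)=\|\psi\|_G$ for all $\psi\in H^1(M)$. In particular, $v_M$ is a seminorm.}

\medskip
In dimension 4 both answers are negative.

\sub{Theorem 2.} {\sl There are a closed connected aspherical 4-manifold $M$ and classes $\psi_1,\psi_2\in H^1(M)$ such that $v_M(\psi_1)=v_M(\psi_2)=0$ and $v_M(p\psi_1+q\psi_2)>0$ for all non-zero integers $p,q$.}

\medskip
The Gromov norm vanishes on the span of $\psi_1,\psi_2$, so (0.1) is strict for all the classes $p\psi_1+q\psi_2$ with $pq\neq0$.

A stable form of Gabai's theorem does hold in dimension 4. Let $\psi\in H^1(M)$ be primitive and let $\hat M\to M$ be the associated infinite cyclic covering. The hypersurfaces dual to $\psi$ lift to $\hat M$, and their lifts represent one class $y\in H_3(\hat M;\Z)$, see Sect.~1.2. Let $s_M(\psi)$ be the infimum of $\|Z\|$ over all maps of closed 3-manifolds $Z\to\hat M$ representing $y$. Then
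$$\|\psi\|_G\leq s_M(\psi)\leq v_M(\psi). \eqno(0.2)$$

\sub{Theorem 3.} {\sl Let $M$ be a closed connected 4-manifold and let $\psi\in H^1(M)$ be primitive. For any closed simply connected 4-manifold $N$ we have $v_{M\#N}(\psi)\geq s_M(\psi)$. Equality holds when $N$ is a connected sum of sufficiently many copies of $\CP\#\CPb$.}

\medskip
The number $s_M(\psi)$ is a homotopy invariant of the pair $(M,\psi)$. In contrast, $v_M(\psi)$ is not even a topological invariant.

\sub{Theorem 4.} {\sl There are closed connected 4-manifolds $M,M'$, a homeomorphism $h:M'\to M$, and a primitive class $\psi\in H^1(M)$ such that $v_M(\psi)=0$ and $v_{M'}(h^*\psi)>0$. The manifold $M'$ is symplectic and has polycyclic fundamental group.}

\medskip
Sections 1--3 contain preliminary lemmas on infinite cyclic coverings, graph manifolds, and surgery. Theorems 1--4 are proven in Sect.~4--7, one in each section. Special cases are discussed in Sect.~8, together with the case of 2-knots, which we leave open.

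\sect{1. Infinite cyclic coverings}

\sub{1.1. The seminorm $\|\cdot\|_1$.} We need three standard facts, see [Gr], [Fr].

(a) Continuous maps do not increase $\|\cdot\|_1$.

(b) The number $\|\alpha\|_1$ is the supremum of $\langle c,\alpha\rangle$ over all real singular cocycles $c$ such that $|c(\sigma)|\leq1$ for every singular simplex $\sigma$.

(c) A map of connected CW-spaces inducing an isomorphism of fundamental groups preserves $\|\cdot\|_1$. This is Gromov's mapping theorem.

\sub{1.2. The class $y$.} Let $M$ be a closed connected $m$-manifold and let $\psi\in H^1(M)$. A loop on a hypersurface dual to $\psi$ can be pushed off this hypersurface. Hence such a loop lies in the normal subgroup $\Ker\psi\subset\pi_1(M)$.

Suppose that $\psi$ is primitive, i.e., that $\psi:\pi_1(M)\to\Z$ is onto. Let $\rho:\hat M\to M$ be the covering with group $\Ker\psi$ and let $t$ be its positive generating deck transformation. A map $f:M\to\R/\Z$ representing $\psi$ lifts to a proper map $\hat f:\hat M\to\R$, whose proper homotopy class depends only on $\psi$. Pull back the generator of $H^1_c(\R;\Z)$ along $\hat f$, and let $y\in H_{m-1}(\hat M;\Z)$ be the Poincar\'e dual of the resulting class.

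Every hypersurface $Y$ dual to $\psi$ is the preimage of the regular value $0$ under a suitable $f$. Then $\hat Y=\hat f^{-1}(0)$ is a lift of $Y$ representing $y$. We have $t_*y=y$ and $\rho_*y=[Y]$.

The proof of the next lemma is Gromov's averaging argument for amenable coverings.

\sub{1.3. Lemma.} {\sl For primitive $\psi$, we have $\|y\|_1=\|\psi\|_G$.}

\pf By 1.1(a), $\|y\|_1\geq\|\psi\|_G$. Let $c$ be a singular $(m-1)$-cocycle on $\hat M$ with values in $[-1,1]$. Fix a translation invariant mean $\mu$ on the bounded functions $\Z\to\R$. For a singular simplex $\sigma$ in $M$ with a lift $\hat\sigma$, put
$$\bar c(\sigma)=\mu\bigl(i\mapsto c(t^i\hat\sigma)\bigr).$$
This does not depend on the lift and defines a cocycle on $M$ with values in $[-1,1]$. Since $y$ is $t$-invariant,
$$\langle\bar c,\rho_*y\rangle=\mu\bigl(i\mapsto\langle c,t^i_*y\rangle\bigr)=\langle c,y\rangle .$$
By 1.1(b), $\|\psi\|_G\geq\|y\|_1$.

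\sect{2. Graph manifolds}

\sub{2.1. Simplicial volume in dimension 3.} The simplicial volume of closed 3-manifolds is additive under connected sums. By geometrization, it is proportional to the total volume of the hyperbolic pieces, see [Gr], [So]. Hence its values form a well-ordered subset of $\R$, see [Th2, Ch.~6]. Therefore the infima defining $v_M$ and $s_M$ are attained when $\dim M=4$.

The equality $\|Y\|=0$ holds if and only if $Y$ is a graph manifold in the sense of Waldhausen. This means that a finite family of disjoint tori, possibly compressible, cuts $Y$ into pieces $S\times S^1$, where $S$ is a compact connected planar surface. This class of manifolds is closed under connected sums, see [Ma, Sect.~2.4].

\sub{2.2. Lemma.} {\sl Let $\Gamma$ be a group in which the centralizer of every element $\neq1$ is isomorphic to $\Z$ or $\Z^2$. Let $Y$ be a closed 3-manifold with $\|Y\|=0$, and let $j:Y\to K(\Gamma,1)$ be a map such that $j_*[Y]\neq0$ in $H_3(\Gamma;\Q)$. Then $Y$ contains an embedded torus $T$ such that $j_*:\pi_1(T)\to\Gamma$ is injective.}

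\pf Cut $Y$ along tori as in Sect.~2.1, and suppose that $j_*$ is injective on none of them. The group $\Gamma$ is torsion-free. So for each of these tori $T$, the kernel of $\pi_1(T)\to\Gamma$ contains a primitive element. Hence $j|_T$ extends to a solid torus $V_T$ bounded by $T$. Glue a copy of $V_T$, with this extension, to each of the two sides of $T$. Each piece $P=S\times S^1$ becomes a closed 3-manifold $\bar P$ mapped to $K(\Gamma,1)$. The two copies of $V_T$ have opposite orientations, and so $j_*[Y]$ is the sum of the classes of the manifolds $\bar P$.

We claim that each homomorphism $\pi_1(\bar P)\to\Gamma$ factors through a group with trivial $H_3$. This gives $j_*[Y]=0$, a contradiction. Note that $\pi_1(\bar P)$ is a quotient of $\pi_1(P)$. Let $z\in\pi_1(P)$ be the class of the circle factor.

If $j_*(z)\neq1$, then the image of $\pi_1(\bar P)$ lies in the centralizer of $j_*(z)$, which is $\Z$ or $\Z^2$.

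Suppose that $j_*(z)=1$. Let $\bar S$ be obtained from $S$ by capping with discs those boundary circles which are killed by $j_*$. Then $\pi_1(P)\to\Gamma$ factors through the free group $\pi_1(\bar S)$. The meridian of a solid torus glued to $P$ has the form $z^ac^b$, where $c$ is a boundary circle of $S$. Since $j_*(c)^b=1$, either $b=0$ or $j_*(c)=1$. In both cases the meridian is trivial in $\pi_1(\bar S)$. Thus $\pi_1(\bar P)\to\Gamma$ factors through $\pi_1(\bar S)$.

\sect{3. Surgery on 4-manifolds}

In this section $\pi$ is a finitely presented group. A {\it $\pi$-manifold} is a closed connected 4-manifold $M$ with a map $c:M\to K(\pi,1)$. We call it {\it marked} if $c$ induces an isomorphism of fundamental groups. A class $\psi\in H^1(\pi)$ and its pull-back to $M$ are denoted by the same letter. Since $\Omega_4(K(\pi,1))=\Z\oplus H_4(\pi;\Z)$, two $\pi$-manifolds are bordant if and only if they have the same signature and the same class $c_*[M]$.

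The following lemma is well known and goes back to Wall and Kreck, cf.\ [Kr].

\sub{3.1. Lemma.} {\sl Two bordant marked $\pi$-manifolds become diffeomorphic after connected sums with $S^2$-bundles over $S^2$. The diffeomorphism can be chosen to preserve the orientations and the markings.}

\pf Let $U\to K(\pi,1)$ be a connected bordism between the two manifolds. After surgeries on interior loops, we can assume that $\pi_1(U)\to\pi$ is an isomorphism. Then both boundary inclusions are isomorphisms on $\pi_1$. By handle trading [Wa], $U$ has a handle decomposition with handles of indices 2 and 3 only. The 2-handles are attached along null-homotopic circles. So the level between the 2-handles and the 3-handles is the connected sum of the lower boundary with $S^2$-bundles over $S^2$. Turning $U$ upside down, we get the same description of this level in terms of the upper boundary.

\sub{3.2. Lemma.} {\sl Let $M_1$ be a $\pi$-manifold such that $\pi_1(M_1)\to\pi$ is onto. Let $Z\subset M_1$ be a hypersurface dual to $\psi\in H^1(\pi)$. Then $M_1$ is bordant to a marked $\pi$-manifold $M_2$ containing a hypersurface $Z_2$ dual to $\psi$ with $\|Z_2\|=\|Z\|$.}

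\pf The kernel of $\pi_1(M_1)\to\pi$ is normally generated by finitely many disjoint embedded loops, which we take transverse to $Z$. Each of them has intersection number zero with $Z$. If one of the loops meets $Z$, then it has two consecutive intersection points of opposite signs. Remove from $Z$ small balls around these points, and add a thin tube $S^2\times[0,1]$ along the arc between them.

The result is an oriented hypersurface homologous to $Z$ and having two fewer intersections with the loops. Abstractly, we have either taken the connected sum of two components of $Z$ or added a summand $S^1\times S^2$. So the simplicial volume is unchanged. Repeating this, we obtain a hypersurface $Z_2$ disjoint from the loops. Surgery on the loops, performed away from $Z_2$, produces $M_2$.

\sect{4. Proof of Theorem 1}

The proof combines surgery with the mapping theorem, as does the proof in [CL]. The additional difficulty is to keep the representative embedded. We deal with it by repeatedly cutting $M$ open. On the level of groups, this corresponds to enlarging the edge group of an HNN-splitting, as in [BS].

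\sub{4.1.} Put $m=\dim M\geq5$. The Gromov norm is homogeneous, and parallel copies show that $v_M(n\psi)\leq|n|\,v_M(\psi)$ for $n\in\Z$. In view of (0.1), it suffices to prove that $v_M(\psi)\leq\|\psi\|_G$ for primitive $\psi$. Such a class is dual to a connected hypersurface, see [MP].

Let $Y$ be any connected hypersurface dual to $\psi$. It does not separate $M$. Cutting $M$ along $Y$ gives a connected cobordism $W$, which we identify with the part of $\hat M$ between $\hat Y$ and $t\hat Y$. Put $K_0(Y)=\hat Y$ and
$$K_j(Y)=W\cup tW\cup\dots\cup t^{j-1}W\qquad(j\geq1).$$
Let $\nu_j(Y)$ be the seminorm of the class $[\hat Y]\in H_{m-1}(K_j(Y);\R)$. Then $\nu_0(Y)=\|Y\|$, and the sequence $\nu_j(Y)$ is non-increasing. We claim that
$$\lim_{j\to\infty}\nu_j(Y)=\|\psi\|_G. \eqno(4.1)$$

Each $\nu_j(Y)$ is at least $\|y\|_1$. Conversely, let $z$ be a real cycle in $\hat M$ representing $y$. For large $r$, both $z$ and a homology between $z$ and $\hat Y$ lie in $t^{-r}K_{2r}(Y)$. Hence $t^rz$ is homologous in $K_{2r}(Y)$ to $t^r\hat Y$, and therefore to $\hat Y$. So $\nu_{2r}(Y)$ does not exceed the $\ell^1$-norm of $z$. Thus the limit is $\|y\|_1$, and Lemma 1.3 gives (4.1).

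\sub{4.2. Lemma.} {\sl For every connected hypersurface $Y$ dual to $\psi$, there is a connected hypersurface $Y'$ dual to $\psi$ such that $\nu_j(Y')=\nu_{j+1}(Y)$ for all $j\geq0$.}

\pf Choose a handle decomposition of $W$, based on $\hat Y$, in which the handles are attached in the order of their indices. Let $\hat Y'\subset\operatorname{Int}W$ be the level between the handles of index $\leq2$ and those of index $\geq3$. It splits $W$ into a lower part $W_-$ and an upper part $W_+$. The interior of $W$ embeds in $M$. Hence $\hat Y'$ projects to a hypersurface $Y'\subset M$ homologous to $Y$.

The manifold $W_+$ is built on $\hat Y'$ from handles of index $\geq3$. The manifold $W_-$, turned upside down, is built on $\hat Y'$ from handles of index $\geq m-2\geq3$. This is the only place where we need $m\geq5$. Since $W$ is connected, it follows that $Y'$ is connected.

The part of $\hat M$ between $\hat Y'$ and $t\hat Y'$ is $W_+\cup tW_-$. Therefore
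$$K_{j+1}(Y)=W_-\cup K_j(Y')\cup t^jW_+ .$$
So, up to homotopy, $K_{j+1}(Y)$ is obtained from $K_j(Y')$ by attaching cells of dimension $\geq3$. The inclusion $K_j(Y')\subset K_{j+1}(Y)$ is then an isomorphism on $\pi_1$. It carries $[\hat Y']$ to $[\hat Y]$, and the lemma follows from 1.1(c).

\sub{4.3.} Start with a connected hypersurface $Y_0$ dual to $\psi$ and put $Y_{k+1}=(Y_k)'$ for $k\geq0$. By Lemma 4.2,
$$\|Y_k\|=\nu_0(Y_k)=\nu_1(Y_{k-1})=\dots=\nu_k(Y_0). \eqno(4.2)$$
By (4.1), these numbers converge to $\|\psi\|_G$. This proves Theorem 1.

\sect{5. Proof of Theorem 2}

\sub{5.1. A surface bundle.} Let $F$ be a closed connected surface of genus $\geq2$. Choose two simple closed curves which fill $F$ and have geometric intersection number $n\geq3$. Let $\tau_1,\tau_2$ be the Dehn twists about these curves. Let $\Sigma$ be a torus with one hole, and let $a,b\subset\Sigma$ be simple closed curves meeting transversely in one point. They freely generate $\pi_1(\Sigma)$. Denote by $E\to\Sigma$ the bundle with fiber $F$ and monodromy $a\mapsto\tau_1$, $b\mapsto\tau_2$. We have an exact sequence
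$$1\to\pi_1(F)\to\pi_1(E)\stackrel{P}{\longrightarrow}\pi_1(\Sigma)\to1 .$$

We use Thurston's construction of pseudo-Anosov maps, see [Th3, Theorem 7] or [FM, Theorem 14.1]. It says that an element of $\pi_1(\Sigma)$ has pseudo-Anosov monodromy whenever its image under the representation
$$a\mapsto\begin{pmatrix}1&n\\0&1\end{pmatrix},\qquad b\mapsto\begin{pmatrix}1&0\\-n&1\end{pmatrix}$$
is hyperbolic. For $n\geq3$ these matrices freely generate a Fuchsian group whose quotient surface has two cusps and one funnel. Its only non-hyperbolic elements are the conjugates of powers of the two generators. A pseudo-Anosov map preserves no non-trivial conjugacy class of $\pi_1(F)$. We obtain the following fact.

\smallskip
$(*)$ {\sl If $g\in\pi_1(E)$ commutes with a non-trivial element of $\pi_1(F)$, then $P(g)$ is conjugate to $a^k$ or to $b^k$ for some $k\in\Z$.}

\sub{5.2. The manifold $M$.} The closed 3-manifold $\partial E$ is connected and aspherical, and it bounds a compact connected 4-manifold. Apply to the latter the relative strict hyperbolization of [CD], [DJW]. By I.~Belegradek [Be, Theorem 1.1 and Sect.~4], this gives a compact connected oriented aspherical 4-manifold $R$ with $\partial R=-\partial E$ and with the following properties: the group $H=\pi_1(\partial E)$ injects into $\pi_1(R)$, and $\pi_1(R)$ is hyperbolic relative to $H$.

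The group $\pi_1(R)$ is torsion-free. Hence $H$ is malnormal in it, and an element of $\pi_1(R)$ not conjugate into $H$ has infinite cyclic centralizer, see [Os1, Prop.~2.36] and [Os2, Theorem 4.3].

Put $M=E\cup R$. Since $H$ also injects into $\pi_1(E)$, the manifold $M$ is aspherical and
$$\pi_1(M)=\pi_1(E)*_H\pi_1(R).$$
Let $Y_1,Y_2\subset E$ be the preimages of $a,b$, and let $\psi_1,\psi_2\in H^1(M)$ be the dual classes. The mapping torus of a Dehn twist is a graph manifold. So $\|Y_1\|=\|Y_2\|=0$, and $v_M(\psi_1)=v_M(\psi_2)=0$.

Fix non-zero integers $p,q$ and put $\psi=p\psi_1+q\psi_2$. The restriction of $\psi$ to $\pi_1(E)$ is pulled back from a class on $\Sigma$ which takes the values $\pm q$ on $a$ and $\pm p$ on $b$. In particular $\psi\neq0$. Put $\Gamma=\Ker\psi\subset\pi_1(M)$.

\sub{5.3. Lemma.} {\sl The centralizer in $\Gamma$ of any non-trivial $z\in\Gamma$ is infinite cyclic.}

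\pf The group $\pi_1(M)$ is torsion-free, so it suffices to show that the centralizer $C$ of $z$ in $\Gamma$ is cyclic. Consider the Bass--Serre tree of the amalgam. Its vertices are of two types, $E$ and $R$, and each edge joins vertices of different types. Since $H$ is malnormal in $\pi_1(R)$, only the identity fixes two distinct edges at an $R$-vertex.

Suppose that $z$ fixes no vertex. Then $C$ acts by translations on the axis of $z$. This action is faithful by the preceding remark, so $C$ is cyclic.

Suppose that $z$ fixes a vertex but no $E$-vertex. Then it fixes exactly one $R$-vertex and no edge. The group $C$ fixes this vertex and is cyclic by Sect.~5.2.

Suppose finally that $z$ fixes an $E$-vertex. There is only one such vertex, since a path between two $E$-vertices passes through an $R$-vertex. Hence $C$ fixes it. As $\Gamma$ is normal, we can assume that $C\subset\pi_1(E)$. The class $\psi$ vanishes neither on $a$ nor on $b$. So $(*)$ shows that an element of $\Gamma\cap\pi_1(E)$ commuting with a non-trivial element of $\pi_1(F)$ must itself lie in $\pi_1(F)$.

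If $z\in\pi_1(F)$, this gives $C\subset\pi_1(F)$, and centralizers in $\pi_1(F)$ are cyclic. If $z\notin\pi_1(F)$, it gives $C\cap\pi_1(F)=1$. Then $P$ embeds $C$ into the centralizer of $P(z)\neq1$ in the free group $\pi_1(\Sigma)$, which is cyclic.

\sub{5.4.} Let $Y\subset M$ be a hypersurface dual to $\psi$. By Sect.~1.2, $Y$ lifts to the covering of $M$ with group $\Gamma$, which is a $K(\Gamma,1)$. The class of the lift is non-zero in $H_3(\Gamma;\Q)$, because it projects to the Poincar\'e dual of $\psi$. By Lemma 5.3, $\Gamma$ satisfies the hypothesis of Lemma 2.2 and has no subgroup isomorphic to $\Z^2$. Hence $\|Y\|>0$. The infimum defining $v_M(\psi)$ is attained, so $v_M(\psi)>0$. This proves Theorem 2.

\sect{6. Proof of Theorem 3}

\sub{6.1.} The degree one map $M\#N\to M$ collapsing $N$ lifts to the infinite cyclic coverings and carries the class $y$ of $M\#N$ to that of $M$. So any hypersurface in $M\#N$ dual to $\psi$ gives a singular 3-manifold in $\hat M$ representing $y$. This proves that $v_{M\#N}(\psi)\geq s_M(\psi)$.

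\sub{6.2.} Choose a map $Z\to\hat M$ representing $y$ with $\|Z\|=s_M(\psi)$. Choose also a connected hypersurface $Y\subset M$ dual to $\psi$. Since $\Omega_3(\hat M)=H_3(\hat M;\Z)$, there are a compact connected 4-manifold $V$ with $\partial V=Z\sqcup(-Y)$ and a map $g:V\to\hat M$ extending the given map of $Z$ and the lift $Y\to\hat Y$.

Let $Y\times[-1,1]$ be a tubular neighborhood of $Y$ in $M$. Attach $V\times[-1,1]$ to $M\times[0,1]$ along the copy of $Y\times[-1,1]$ in $M\times1$. We obtain a bordism from $M$ to a closed connected 4-manifold $M_1$. The latter is made by cutting $M$ along $Y$ and inserting $V\cup_Z(-V)$. In particular, $Z$ is embedded in $M_1$.

Deform the identity of $M$ so that it collapses $Y\times[-1,1]$ onto $Y$, and map $V\times[-1,1]$ to $M$ by means of $\rho g$. This gives a map of the whole bordism to $M$. Its restriction $u:M_1\to M$ has degree one, and so is onto on $\pi_1$.

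On the inserted part $V\cup_Z(-V)$, the map $u$ lifts to $\hat M$ so that both boundary components go to $\hat Y$. Let $f:M\to\R/\Z$ be a map representing $\psi$ with $f^{-1}(0)=Y$. On the inserted part, $fu$ is then homotopic to the constant map $0$ relative to the boundary. It follows that $u^*\psi$ is dual to a boundary copy of $Y$. This copy is homologous in $M_1$ to $Z$.

Put $\pi=\pi_1(M)$. By Lemma 3.2, $M_1$ is bordant to a marked $\pi$-manifold $M_2$ containing a hypersurface dual to $\psi$ of simplicial volume $\|Z\|$. The marked $\pi$-manifolds $M_2$ and $M$ are bordant. By Lemma 3.1, such a hypersurface also exists in a connected sum of $M$ with $S^2$-bundles over $S^2$. It survives further connected sums. The twisted bundle is $\CP\#\CPb$, and
$$(S^2\times S^2)\#\CP\#\CPb\cong2(\CP\#\CPb).$$
Hence such a hypersurface exists in $M\#k(\CP\#\CPb)$ for all large $k$. This proves Theorem 3.

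\sect{7. Proof of Theorem 4}

The manifold $M'$ will be a blown-up branched covering of a torus bundle. The use of branched coverings to obtain a canonical class pulled back from the fundamental group is due to R.~Gompf [Go].

\sub{7.1. A torus bundle.} Let $B$ be the mapping torus of the automorphism
$$A=\begin{pmatrix}2&1\\1&1\end{pmatrix}$$
of the 2-torus, and put $X=B\times S^1$. The manifold $X$ is aspherical, has signature and Euler characteristic zero, and fibers over a 2-torus with torus fiber $F$. Its fundamental group is the polycyclic group
$$\pi=(\Lambda\rtimes_A\Z)\times\Z,\qquad\Lambda=\pi_1(F)=\Z^2 .$$
The center of $\pi$ is the last factor $\Z$. Since $\det(A-1)=-1$, the homology of $X$ is torsion-free and $H_1(X)=\pi/\Lambda=\Z^2$.

The sum of the unit area forms of the fiber and the base is a symplectic form $\omega$ on $X$. Its class is integral, $\langle\omega,F\rangle=1$, and $\langle\omega^2,X\rangle=2$. The vertical tangent bundle is pulled back from a circle and is therefore trivial. So the canonical class of $X$ is zero.

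\sub{7.2. The manifold $M'$.} For every large $k$, Donaldson's theorem [Do] provides a symplectic surface $D\subset X$ dual to $2k[\omega]$. By E.~Giroux [Gi], one can choose $D$ so that the complement of an open tubular neighborhood of $D$ is a Weinstein domain. This complement is built from handles of index $\leq2$. Dually, $X$ is obtained from a disc bundle over $D$ by attaching handles of index $\geq2$.

Let $p:X'\to X$ be a double covering branched along $D$. It exists because $[D]$ is even. Each of the handles just mentioned lifts to two handles in $X'$. These are attached to a disc bundle over $D$. The attaching circle of a 2-handle and the attaching circles of its two lifts all project to the same loop in $D$. Hence $\pi_1(X')$ and $\pi_1(X)$ are the same quotient of $\pi_1(D)$, and $p$ is an isomorphism on $\pi_1$.

By [Go], the manifold $X'$ is symplectic, with real canonical class
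$$\kappa=k\,p^*[\omega].$$
We have $D\cdot D=8k^2=-\chi(D)$. The usual formulas for double branched coverings give $\chi(X')=8k^2$ and $\sigma(X')=-4k^2$. Put $M'=X'\#\CPb$, and let $p$ also denote the induced map $M'\to X$ of degree 2. Then $M'$ is a symplectic marked $\pi$-manifold with
$$b^+(M')=2k^2+1,\qquad b^-(M')=6k^2+2 .$$

Let $e\in H^2(M')$ be the exceptional class. By Taubes' theorem [Tau], the canonical class $\kappa+e$ of $M'$ is a Seiberg--Witten basic class. So is $\kappa-e$, since a diffeomorphism of $M'$ changes the sign of $e$ and fixes $\kappa$. As $b^+(M')>1$, the adjunction inequality applies, see [KM] and [GS, Theorem 2.4.8]. It says that every basic class vanishes on an embedded torus $T$ with $T\cdot T=0$. Consequently,
$$\langle\kappa,T\rangle=0\quad\mbox{for every embedded torus $T\subset M'$ with $T\cdot T=0$}. \eqno(7.1)$$

\sub{7.3. Lemma.} {\sl If $\theta\in H^1(M')=H^1(\pi)$ does not vanish on the center of $\pi$, then $v_{M'}(\theta)>0$.}

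\pf The group $\Gamma=\Ker\theta$ contains $\Lambda$. The quotient $\Gamma/\Lambda$ is an infinite cyclic subgroup of $\pi/\Lambda$ meeting the image of the center trivially. Hence $\Gamma=\Lambda\rtimes\Z$, where the generator of $\Z$ acts by a non-zero power of $A$. No such power fixes a non-zero vector. So the centralizer in $\Gamma$ of a non-trivial element of $\Lambda$ is $\Lambda$, and the centralizer of an element outside $\Lambda$ is infinite cyclic. In particular, every subgroup of $\Gamma$ isomorphic to $\Z^2$ has finite index in $\Lambda$.

Suppose that $\theta$ is dual to a hypersurface $Y\subset M'$ with $\|Y\|=0$. The map $p|_Y$ lifts to the covering of $X$ with group $\Gamma$. The class of the lift is rationally non-zero, since $p_*[Y]$ is twice the Poincar\'e dual of $\theta$ in $X$. By Lemma 2.2, $Y$ contains an embedded torus $T$ whose fundamental group maps isomorphically onto a finite index subgroup of $\Lambda$. As $X$ is aspherical, $p_*[T]=n[F]$ with $n\neq0$. Thus
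$$\langle\kappa,T\rangle=k\langle\omega,nF\rangle=kn\neq0 .$$
But $T$ can be pushed off $Y$, so $T\cdot T=0$. This contradicts (7.1). Since the infimum defining $v_{M'}(\theta)$ is attained, the lemma follows.

\sub{7.4. The manifold $M$.} Let $\psi\in H^1(\pi)$ be the projection onto the last factor. It is primitive and is dual in $X$ to the graph manifold $B$. The folding map of degree 2 makes $X\#X$ a $\pi$-manifold in which $\psi$ is dual to $B\sqcup B$. By Lemma 3.2, there is a marked $\pi$-manifold $L$ of signature zero, representing $2[X]\in H_4(\pi;\Z)$, with $v_L(\psi)=0$. It does not depend on $k$. For large $k$, the numbers
$$\alpha=b^+(M')-b^+(L),\qquad\beta=b^-(M')-b^-(L)$$
are positive, and we put
$$M=L\,\#\,\alpha\CP\,\#\,\beta\CPb .$$
Then $v_M(\psi)=0$.

The marked $\pi$-manifolds $M$ and $M'$ have the same signature, the same Euler characteristic, and the same class $2[X]$. By Lemma 3.1, they become diffeomorphic after connected sums with $S^2$-bundles over $S^2$. Both have a summand $\CPb$, so all these bundles can be replaced by $S^2\times S^2$. Thus $M$ and $M'$ are stably diffeomorphic.

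We now apply the cancellation theorem of D.~Crowley and J.~Sixt [CS, Theorem 1.1]. In dimension 4 it yields homeomorphisms, polycyclic groups being good in the sense of [FQ]. We need the following form of it.

\smallskip
{\sl For each polycyclic group $\pi$ there is an integer $r$ with the following property. Suppose that two closed connected 4-manifolds with fundamental group $\pi$ are stably diffeomorphic and have the same Euler characteristic. If one of them has $r$ connected summands $S^2\times S^2$, then they are homeomorphic.}

\smallskip
Take $k$ so large that $\alpha,\beta>r$. Then $\alpha\CP\#\beta\CPb$ has $r$ summands $S^2\times S^2$. Hence there is a homeomorphism $h:M'\to M$. The induced isomorphism of fundamental groups preserves the center. So $h^*\psi$ does not vanish on the center, and $v_{M'}(h^*\psi)>0$ by Lemma 7.3. This proves Theorem 4.

\sect{8. Special cases and remarks}

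\sub{8.1. Finitely presented kernels.} Suppose that $m=\dim M\geq5$, that $\psi$ is primitive, and that $\Gamma=\Ker\psi$ is finitely presented. Then the infimum defining $v_M(\psi)$ is attained.

Indeed, with $Y_0$ as in Sect.~4.3, $\Gamma$ is the direct limit of the groups $G_r=\pi_1(t^{-r}K_{2r}(Y_0))$. Since $\Gamma$ is finitely presented, the map $G_r\to\Gamma$ has a section for some $r$. Since $\pi_1(Y_0)$ is finitely generated, after increasing $r$ the inclusion homomorphism $\pi_1(\hat Y_0)\to G_r$ factors through $\Gamma$ via this section. The class of $\hat Y_0$ in $H_{m-1}(G_r;\R)$ is then the image of the class of $y$ in $H_{m-1}(\Gamma;\R)$. By 1.1(a) and 1.1(c), $\nu_{2r}(Y_0)\leq\|y\|_1$. By (4.2) and Lemma 1.3, $\|Y_{2r}\|=\|\psi\|_G$.

\sub{8.2. The inequalities (0.2).} Both of them can be strict. Let $M$ be as in Theorem 2 and let $\psi=\psi_1+\psi_2$. The argument of Sect.~5.4 applies to any singular 3-manifold in $\hat M$ representing $y$. Hence $\|\psi\|_G=0<s_M(\psi)$. By Theorem 3, the failure of the triangle inequality persists after connected sum with any closed simply connected 4-manifold. It also persists if one allows topological locally flat hypersurfaces.

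For the manifold $M'$ of Theorem 4, we have $s_{M'}(h^*\psi)=s_M(\psi)=0<v_{M'}(h^*\psi)$. Here the class is represented by a graph manifold which is topologically locally flat, but by no smoothly embedded one.

\sub{8.3. Knots.} Let $M$ be obtained by surgery on a smooth $n$-knot in $S^{n+2}$, and let $\psi$ generate $H^1(M)$. For $n\geq3$, Theorem 1 shows that (0.1) is an equality. For $n=2$, the number $\|\psi\|_G$ is Ruberman's norm of the knot [Ru]. The manifolds constructed in Sect.~5 and 7 have $b_1\geq2$ and so do not arise from knots. We do not know whether (0.1) can be strict for a 2-knot.

\sect{Bibliography}

\bib{Be} I. Belegradek, {\it Aspherical manifolds with relatively hyperbolic fundamental groups}, Geom. Dedicata 129 (2007), 119--144.

\bib{BS} R. Bieri, R. Strebel, {\it Almost finitely presented soluble groups}, Comment. Math. Helv. 53 (1978), 258--278.

\bib{CD} R. Charney, M. Davis, {\it Strict hyperbolization}, Topology 34 (1995), 329--350.

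\bib{CL} D. Crowley, C. L\"oh, {\it Functorial seminorms on singular homology and (in)flexible manifolds}, Algebr. Geom. Topol. 15 (2015), 1453--1499.

\bib{CS} D. Crowley, J. Sixt, {\it Stably diffeomorphic manifolds and $l_{2q+1}(\Z[\pi])$}, Forum Math. 23 (2011), 483--538.

\bib{DJW} M. Davis, T. Januszkiewicz, S. Weinberger, {\it Relative hyperbolization and aspherical bordisms: an addendum to ``Hyperbolization of polyhedra''}, J. Differential Geom. 58 (2001), 535--541.

\bib{Do} S. Donaldson, {\it Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996), 666--705.

\bib{FL} S. Friedl, W. L\"uck, {\it $L^2$-Euler characteristics and the Thurston norm}, Proc. London Math. Soc. 118 (2019), 857--900.

\bib{FM} B. Farb, D. Margalit, A primer on mapping class groups. Princeton Univ. Press, 2012.

\bib{FQ} M. Freedman, F. Quinn, Topology of 4-manifolds. Princeton Univ. Press, 1990.

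\bib{Fr} R. Frigerio, Bounded cohomology of discrete groups. Amer. Math. Soc., 2017.

\bib{Ga} D. Gabai, {\it Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983), 445--503.

\bib{Gi} E. Giroux, {\it Remarks on Donaldson's symplectic submanifolds}, Pure Appl. Math. Q. 13 (2017), 369--388.

\bib{Go} R. Gompf, {\it On symplectically aspherical manifolds with nontrivial $\pi_2$}, Math. Res. Lett. 5 (1998), 599--603.

\bib{Gr} M. Gromov, {\it Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982), 5--99.

\bib{GS} R. Gompf, A. Stipsicz, 4-manifolds and Kirby calculus. Amer. Math. Soc., 1999.

\bib{JKS} A. Jaikin-Zapirain, M. Kudlinska, P. S\'anchez-Peralta, {\it Thurston norm, polytopes and splitting complexity}, arXiv:2606.31774.

\bib{KM} P. Kronheimer, T. Mrowka, {\it The genus of embedded surfaces in the projective plane}, Math. Res. Lett. 1 (1994), 797--808.

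\bib{Kr} M. Kreck, {\it Surgery and duality}, Ann. of Math. 149 (1999), 707--754.

\bib{LP} J.-F. Lafont, Ch. Pittet, {\it Comparing seminorms on homology}, Pacific J. Math. 259 (2012), 373--385.

\bib{Ma} S. Matveev, Algorithmic topology and classification of 3-manifolds. Springer, 2003.

\bib{MP} W. Meeks, J. Patrusky, {\it Representing codimension-one homology classes by embedded submanifolds}, Pacific J. Math. 68 (1977), 175--176.

\bib{Os1} D. Osin, {\it Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006), no. 843.

\bib{Os2} D. Osin, {\it Elementary subgroups of relatively hyperbolic groups and bounded generation}, Internat. J. Algebra Comput. 16 (2006), 99--118.

\bib{Ru} D. Ruberman, {\it Seifert surfaces of knots in $S^4$}, Pacific J. Math. 145 (1990), 97--116.

\bib{So} T. Soma, {\it The Gromov invariant of links}, Invent. Math. 64 (1981), 445--454.

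\bib{Tan} M. Taniguchi, {\it Seifert hypersurfaces of 2-knots and Chern--Simons functional}, arXiv:1910.02234.

\bib{Tau} C. Taubes, {\it The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994), 809--822.

\bib{Th1} W. Thurston, {\it A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. 59 (1986), no. 339, 99--130.

\bib{Th2} W. Thurston, The geometry and topology of three-manifolds. Lecture notes, Princeton University, 1980.

\bib{Th3} W. Thurston, {\it On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988), 417--431.

\bib{Wa} C. T. C. Wall, {\it Geometrical connectivity I}, J. London Math. Soc. (2) 3 (1971), 597--604.

\end{document}
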